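\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wC}{\widehat{\mathbb{C}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Width}{\mathcal{W}}
\newcommand{\fm}{\mathrm{fm}}
\newcommand{\brho}{\boldsymbol{\rho}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\re}{Re}
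\DeclareMathOperator{\im}{Im}

\title[Carpet hyperbolic components and the Schwarz lemma]{Boundedness of Sierpinski Carpet Hyperbolic Components via the Schwarz Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Dudko and Luo that a Sierpinski carpet hyperbolic component of disjoint type is bounded, and that the multipliers identify its closure with a closed polydisk. The \emph{a priori} bounds are proved for the hyperbolic maps themselves, using the Schwarz lemma, the collar lemma and the length--area method. No Siegel disks are involved. The proof of boundedness does not use the disjoint type hypothesis, so it applies to every Sierpinski carpet hyperbolic component, as conjectured by McMullen.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A rational map of degree $d\ge2$ is \emph{hyperbolic} when all its critical orbits tend to attracting cycles. Let $\Rat_{d,\fm}$ be the space of rational maps of degree $d$ with an ordering of their $d+1$ fixed points, and let $\M_{d,\fm}$ be its quotient by M\"obius conjugacy. The hyperbolic classes form an open set, whose connected components are the \emph{hyperbolic components}. A component is \emph{bounded} if its closure is compact. Forgetting the marking is a proper map, so this is the same as boundedness in the unmarked moduli space $\M_d$.

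We call $\HH$ a \emph{Sierpinski carpet} component if the Julia sets of its maps are homeomorphic to the Sierpinski carpet. It is of \emph{disjoint type} if its maps have $2d-2$ attracting cycles. In that case the multipliers of these cycles define a homeomorphism
\begin{equation}\label{eq:rho}
\brho\colon \HH\longrightarrow \D^{2d-2}.
\end{equation}

\begin{conj}[McMullen \cite{McM95}]\label{conj}
Every Sierpinski carpet hyperbolic component is bounded.
\end{conj}

Dudko and Luo \cite{DLuo} proved the following two theorems for components of disjoint type. Our purpose is to give a simpler proof, which also removes that hypothesis from the boundedness statement.

\begin{maintheorem}[Parameter space]\label{thm:A}
Let $\HH\subset\M_{d,\fm}$ be a Sierpinski carpet hyperbolic component.
\begin{enumerate}
\item $\HH$ is bounded.
\item If $\HH$ is of disjoint type, then \eqref{eq:rho} extends to a homeomorphism $\overline\HH\to\overline{\D}{}^{2d-2}$. In particular, $\partial\HH$ is locally connected.
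\end{enumerate}
\end{maintheorem}

\begin{maintheorem}[Dynamical plane]\label{thm:B}
Let $\HH$ be a Sierpinski carpet hyperbolic component of disjoint type. There is $\varepsilon>0$ such that, for all $[f]\in\overline\HH$, each non-repelling periodic point of $f$, of period $p$, lies in the domain of a quadratic-like restriction $f^p\colon E'\to E$ with $\Mod(E\setminus\overline{E'})\ge\varepsilon$. Straightening these restrictions maps $\overline\HH$ homeomorphically onto the product of $2d-2$ copies of the closed main component of the Mandelbrot set.
\end{maintheorem}

\subsection{Historical background}
Conjecture~\ref{conj} is modeled on Thurston's theorem that acylindrical $3$-manifolds have compact deformation spaces \cite{Thu86}. Pilgrim \cite{Pil94} found the dynamical counterpart of acylindricity: the Julia set of a hyperbolic postcritically finite map is a carpet exactly when no arc joining postcritical points is periodic up to isotopy. Boundedness theorems in special families are due to Epstein \cite{Eps00} and to Nie and Pilgrim \cite{NP20,NP22}. Luo \cite{Luo22} treated geometrically finite degenerations.

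The proof in \cite{DLuo} studies a dense set of maps on $\partial\HH$ having Siegel disks. It relies on the pseudo-Siegel bounds of Dudko and Lyubich \cite{DLy22} and an extension of them, on pacman renormalization \cite{DLS20}, on pinching deformations \cite{CT18}, and on limits on trees of spheres. We use none of these, and no result of \cite{DLuo}.

We do borrow several ideas. The division into arc and loop degeneration and the \emph{pulled-off principle} come from \cite{DLuo}; the latter rests on Pilgrim's criterion. The covering annuli, the pair of maps $(g,\iota)$ in \S\ref{sec:core}, and the idea that wide families of arcs are broken by preimages are due to Kahn \cite{Kah06}. The treatment of loops follows Douady and Hubbard's proof of Thurston's theorem \cite{DH93}, and \S\ref{sec:boundary} uses the standard pullback argument. To our knowledge, the new ingredient is the comparison of distances to the attracting point in \S\ref{sec:arc}.

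\begin{rmk}
In lectures in 2022, Kahn announced a proof of Conjecture~\ref{conj} for all types; see \cite[Remark 1.2]{DLuo} and \cite[\S2]{Dud25}. According to \cite{DLuo}, it measures degeneration around the small Julia sets, as we do. We know of no written account, so we cannot compare the two arguments further, and we claim no priority for Theorem~\ref{thm:A}(1). Also, \cite{DLuo} contains bounds for Siegel maps on the boundaries of components that are not of carpet type. We do not recover those.
\end{rmk}

\subsection{\emph{A priori} bounds}
Let $f$ be hyperbolic with carpet Julia set. Remove from $\wC$ the closures of the Fatou components that meet the postcritical set. We call the resulting domain $X$ the \emph{core surface} of $f$, and the removed components its \emph{holes}. We give $X$ its complete hyperbolic metric.

\begin{maintheorem}[\emph{A priori} bounds]\label{thm:C}
There is a constant $K$, depending only on the degree $d$ and the number $n$ of holes, such that
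\begin{enumerate}
\item the closed geodesic around each hole of $X$ has length at most $K$;
\item every closed geodesic of $X$ has length at least $1/K$.
\end{enumerate}
\end{maintheorem}

\subsection{Outline of the proof}
\subsubsection*{Step 1: no arc degeneration}
Suppose that the longest geodesic around a hole has huge length $L$. Each hole $U$ sits in a hyperbolic disk $\Delta_U$, obtained by attaching to $\overline U$ its covering annulus. Since the Julia set is a carpet, boundedly many other Fatou components block all curves crossing this annulus, except for a family of bounded width. This has two incompatible consequences.

First, the blocking components must go around an annulus of circumference $L$, so one of them has diameter of order $L$.

Second, by the Schwarz lemma, deleting the blocking components increases distances of order $L$ inside $U$ by a definite factor. If $U$ is periodic, it follows that an iterate of $f$ pushes points of $U$ outwards across a certain circle, of radius $o(L)$, about the attracting point. But $U$ is attracted to that point, so it cannot reach the circle. Hence all the components involved have diameter $o(L)$.

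\subsubsection*{Step 2: no loop degeneration}
Once $L$ is bounded, the moduli of the thin collars of $X$ satisfy Thurston's linear inequality up to a bounded error. The matrix of this inequality has spectral radius less than $1$, so the moduli are bounded.

\subsection*{Structure of the paper}
We list the results that we quote in \S\ref{sec:background} and fix the setting in \S\ref{sec:core}. Step 1 occupies \S\ref{sec:pull} and \S\ref{sec:arc}. Step 2 and Theorem~\ref{thm:A}(1) are in \S\ref{sec:loop}. Components of disjoint type are treated in \S\ref{sec:boundary}. The appendix contains standard facts about Riemann surfaces.

\subsection*{Notations}
The letters $C$ and $c$ denote positive constants that depend only on $d$ and $n$ and may change from line to line. Hyperbolic metrics have curvature $-1$. We write $|E|$ for the measure of a subset of a line or circle.

\section{Background on hyperbolic components}\label{sec:background}

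The complementary components of a Sierpinski carpet in $\wC$ are infinitely many Jordan domains with pairwise disjoint closures. For boundedness we need only two further facts.

\begin{enumerate}
\item[(H1)] The Julia set of a hyperbolic map $f$ has zero area. Every orbit in the Fatou set converges locally uniformly to an attracting cycle. If a path avoids the closure of the postcritical set, the diameters of its lifts under $f^k$ tend to $0$ uniformly \cite[\S19]{Mil06}.
\item[(H2)] Along a hyperbolic component the Julia set moves holomorphically, compatibly with the dynamics \cite{MSS83}. Hence the number $n$ of holes is constant on a carpet component.
\end{enumerate}

In \S\ref{sec:boundary} we also use the straightening theorem \cite{DH85} and the following results.

\begin{enumerate}
\item[(H3)] On a component of disjoint type the attracting cycles can be labeled continuously, and \eqref{eq:rho} is a homeomorphism \cite[Theorem 9.3]{Mil12}.
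\item[(H4)] A rational map of degree $d$ has at most $2d-2$ non-repelling cycles \cite{Shi87}.
\item[(H5)] Consider an algebraic family of rational maps over an irreducible quasi-projective variety, in which the periods of attracting cycles are bounded. Then either all its members are M\"obius conjugate, or they are flexible Latt\`es maps \cite[Theorem 2.2]{McM87}.
\item[(H6)] Consider a sequence of quadratic-like maps with connected Julia sets and moduli at least $\varepsilon$. If the filled Julia sets lie in a bounded subset of $\C$ and have diameters bounded below, then a subsequence converges in the Carath\'eodory topology to a map of the same kind \cite[Theorem 5.8]{McM94}.
\end{enumerate}

\section{Core surfaces}\label{sec:core}

\subsection{Covering annuli and disks}
Let $S$ be the complement in $\wC$ of the closures of $m\ge3$ Jordan domains (\emph{holes}) with disjoint closures. For a hole $V$, let $\ell_V(S)$ be the length of the closed geodesic around $V$. The covering space of $S$ associated with this geodesic is the annulus
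\[
A_V(S)=\{x+iy:\ x\in\R/\ell_V(S)\Z,\ 0<y<\pi\},
\]
with hyperbolic metric $|dz|/\sin y$. Its \emph{bottom} $\{y=0\}$ corresponds to $\partial V$, and the geodesic is $\{y=\pi/2\}$. The \emph{funnel} $\{y<\pi/2\}$ embeds in $S$ as a collar of $V$, and different funnels have disjoint closures. Gluing $\overline V$ to the bottom by this embedding gives a simply connected Riemann surface
\[
\Delta_V(S)=A_V(S)\cup\overline V .
\]
It projects holomorphically onto $S\cup\overline V$, so it is a hyperbolic disk.

An \emph{arc} is a path in $\overline S$ with ends on $\partial S$. Homotopies of arcs keep the ends on $\partial S$, and an arc is \emph{peripheral} if it is homotopic to a constant. Each non-peripheral class is represented by a unique geodesic orthogonal to the geodesics around its two holes. We call the class \emph{short} if the segment between these two geodesics has length at most $1/2$.

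The covering $A_V(S)\to S$ extends continuously to the bottom and to countably many disjoint open intervals in the \emph{top} $\{y=\pi\}$. There is one interval for each oriented non-peripheral class starting on $\partial V$: the arcs of that class lift to paths from the bottom to that interval. Intervals of short classes are also called \emph{short}. By Lemma~\ref{lem:thin}, there are at most $6m$ oriented short classes, and the short intervals cover the top except for a set of length at most $8\pi m$.

\subsection{Pullbacks of the core surface}
Until the end of \S\ref{sec:loop}, $f$ is a hyperbolic map of degree $d$ with carpet Julia set, and its core surface $X$ has $n$ holes. Put $X_k=f^{-k}(X)$. The holes of $X$ form a forward invariant family containing all critical values and all attracting cycles. So $X_{k+1}\subset X_k$, the map $f\colon\overline{X_{k+1}}\to\overline{X_k}$ is a covering, and $\bigcap X_k$ lies in the Julia set. By Euler characteristic, $X_k$ has $d^k(n-2)+2$ holes. There are infinitely many Fatou components, so $n\ge3$.

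A hole of $X_k$ is \emph{old} if it is a hole of $X$, and \emph{new} otherwise. The closure of a new hole lies in $X$. For an old hole $U$, the inclusion $X_k\subset X$ lifts to a holomorphic map
\[
\iota\colon A_U(X_k)\to A_U(X)
\]
which identifies neighborhoods of the two bottoms. It is a covering onto the complement of the lifts of the closed new holes. The maximum principle gives
\begin{equation}\label{eq:funnel}
\im\iota(x+iy)\le y .
\end{equation}
Thus the funnel of $X_k$ at $U$ lies in the funnel of $X$ at $U$.

Now set
\[
N=6\cdot n!,\qquad g=f^N,\qquad Y=X_N,\qquad L=\max_U\ell_U(X).
\]
Then $g$ sends each hole of $X$ to a periodic hole, and it fixes every attracting periodic point. We write $A_U,\Delta_U$ for the objects attached to $X$, and $A'_V,\Delta'_V$ for those attached to $Y$. They have the following properties.

\begin{enumerate}
\item[(P1)] For each hole $V$ of $Y$, the covering $g\colon Y\to X$ lifts to a covering $A'_V\to A_{g(V)}$ of degree $\deg (g|V)$. Together with $g|\overline V$, this gives a proper holomorphic map $g\colon\Delta'_V\to\Delta_{g(V)}$ of degree at most $d^N$. Also $\ell_V(Y)\le d^NL$.
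\item[(P2)] For each old hole $U$, the map $\iota$ extends by the identity on $\overline U$ to a holomorphic map $\iota\colon\Delta'_U\to\Delta_U$. It omits all lifts of closed new holes.
\item[(P3)] For a new hole $V$, the disk $\Delta'_V$ projects into $X$. So each lift $\widetilde V\subset A_U$ of $\overline V$ is the image of $\overline V$ under a holomorphic map $\Delta'_V\to A_U$. The geodesic of $Y$ around $V$ bounds a disk in $X$, so it lifts to a Jordan curve enclosing $\widetilde V$. By the Schwarz lemma, this curve has length at most $d^NL$ in $\Delta_U$.
\end{enumerate}

\section{The pulled-off principle}\label{sec:pull}

\begin{lem}[Pulled-off principle]\label{lem:pull}
A short arc of $Y$ joining old holes is peripheral in $X$.
\end{lem}

\begin{proof}
Let $\beta$ be the geodesic representative of the class, and suppose that it is non-peripheral in $X$. For $0\le j\le N$, the arc $\beta_j=f^j\circ\beta$ of $X_{N-j}$ joins old holes. It is non-peripheral in $X$, since a homotopy to a constant would lift under $f^j$. It consists of a segment of length at most $1/2$ and two pieces in funnels of $X_{N-j}$. By \eqref{eq:funnel} and the Schwarz lemma, $\beta_j$ is short in $X$.

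There are at most $6n\le N$ oriented short classes in $X$. So $\beta_j$ is homotopic to $\beta_i$ in $X$ for some $i<j$. Put $q=j-i$. Lifting the homotopy under $f^q$, we get a homotopy from $\beta_i$ to an $f^q$-lift of $\beta_i$. Its ends stay on the boundaries of old holes, so it is again a homotopy of arcs of $X$. Repeating this, we find for every $k$ an $f^{kq}$-lift of $\beta_i$ that is homotopic to $\beta_i$ in $X$. By (H1), the diameters of these lifts tend to $0$. But $\overline X$ is a compact surface with boundary, so all sufficiently small arcs are peripheral. This is a contradiction.
\end{proof}

\begin{prop}[Barrier]\label{prop:barrier}
For each hole $U$ of $X$ there is a set $B\subset A_U$, the union of at most $C$ lifts of closed new holes of $Y$, such that the curves in $A_U\setminus B$ running from the bottom to the top form a family of extremal width at most $C$.
\end{prop}

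\begin{proof}
The map $\iota\colon A'_U\to A_U$ extends continuously to each short interval. If the class of the interval ends at an old hole, then by Lemma~\ref{lem:pull} the interval is mapped into the bottom of $A_U$. Otherwise it is mapped into a single lift of a closed new hole. Let $B$ be the union of these lifts. Let $T$ be the complement of the short intervals in the top of $A'_U$. By Lemma~\ref{lem:thin}, $B$ and $T$ have at most $C$ components, and $|T|\le C$.

Take a curve in $A_U\setminus B$ from the bottom to the top. Lift it under $\iota$, starting near the bottom of $A'_U$ and continuing as far as possible. Since $\iota$ is a covering onto its image, the far end of the lift leaves every compact subset of $A'_U$. It cannot accumulate on the bottom or on a short interval, because $\iota$ maps these into $B$ or into the bottom of $A_U$. So it accumulates on $T$.

Hence each lift has Euclidean length at least $1$ inside the Euclidean $1$-neighborhood of $T$. This neighborhood has area at most $C$, so the lifts have width at most $C$. By (W1) in the appendix, so do the original curves.
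\end{proof}

\section{Bounds on arc degeneration}\label{sec:arc}

In this section we prove Theorem~\ref{thm:C}(1), in the following form.

\begin{theorem}\label{thm:arc}
$L\le C$.
\end{theorem}

For a hole $U$ of $X$, let $\dist$ and $\dist'$ denote the hyperbolic distances in $\Delta_U$ and $\Delta'_U$. Both are defined on $U$, and $\dist\le\dist'$ there by (P2). Below, ``$L$ is large'' means that $L$ exceeds a threshold depending only on $d$, $n$ and $\eta$.

\subsection{Definite contraction}

\begin{lem}\label{lem:contract}
For each $\eta>0$ there is $\kappa(\eta)\in(0,1]$, depending only on $d,n,\eta$, with the following property. If $L$ is large, $U$ is a hole of $X$, and $z,w\in U$ satisfy $\dist(z,w)\ge\eta L$, then
\[
\dist'(z,w)\ge(1+\kappa(\eta))\dist(z,w).
\]
\end{lem}

\begin{proof}
Identify $\Delta_U$ with the strip $\{|\im\zeta|<\pi/2\}$ so that $z=0$ and $w=t>0$. Then $t=\dist(z,w)$. The vertical lines are the geodesics orthogonal to $\R$. At hyperbolic distance $r$ from $\R$, the hyperbolic gradient of $\re\zeta$ has norm $1/\cosh r$.

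Let $B$ be the barrier of Proposition~\ref{prop:barrier}. For $R>0$, put
\[
G=\{x\in(0,t):\ \dist(x,B)\le R\}.
\]
We claim that $|G|\ge t/2$ for a suitable $R=R(\eta)$. If $x\in(0,t)\setminus G$, there are two possibilities.
\begin{itemize}
\item The vertical line through $x$ misses $B$. This line meets $U$, since $U$ is connected and contains $0$ and $t$. Its part above its highest point in $\overline U$ crosses $A_U$ and has Euclidean length at most $\pi$. By Proposition~\ref{prop:barrier} and (W2), such $x$ have measure at most $C$.
\item The vertical line meets $B$ at distance more than $R$ from $\R$. Still farther from $\R$, it meets one of the curves in (P3) that enclose the components of $B$. These curves have total length at most $CL$, so such $x$ have measure at most $CL/\cosh R$.
\end{itemize}
Since $t\ge\eta L$, the claim follows once $R$ and $L$ are large.

Now consider the function $P=\re\circ\,\iota$ on $\Delta'_U$. Its hyperbolic gradient has norm at most $1$. Suppose that $P(\xi)\in G$. If $\iota(\xi)$ is at distance at least $1$ from $\R$, the norm at $\xi$ is at most $1/\cosh1$. Otherwise $\iota(\xi)$ is within $R+1$ of a point $b\in B$. As $\iota$ omits $b$, the Schwarz lemma for $\iota\colon\Delta'_U\to\Delta_U\setminus\{b\}$ bounds the norm by a constant less than $1$ that depends only on $R$. So the norm is at most some $\theta=\theta(R)<1$ wherever $P\in G$.

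Along any path from $z$ to $w$ in $\Delta'_U$, the function $P$ takes all values in $(0,t)$. Therefore
\[
\dist'(z,w)\ge t-|G|+|G|/\theta\ge t+(1/\theta-1)\,t/2. \qedhere
\]
\end{proof}

\subsection{Periodic components are small}

\begin{lem}\label{lem:small}
Let $\eta>0$. If $L$ is large and $U$ is a periodic hole with attracting periodic point $\alpha$, then $\dist'(\alpha,z)<\eta L$ for all $z\in U$.
\end{lem}

\begin{proof}
Define $\eta_0=\eta$ and $\eta_{j+1}=\kappa(\eta_j/2)\,\eta_j/8$. The intervals $[2\eta_{j+1}L,\,2\eta_jL)$, for $0\le j\le d^N$, are disjoint. The point $\alpha$ has at most $d^N$ preimages $w$ under $g\colon\Delta'_U\to\Delta_U$. So one of these intervals contains none of the numbers $\dist'(\alpha,w)$. For this $j$, put $t=\eta_jL$ and $\kappa=\kappa(\eta_j/2)$. Then every preimage $w$ satisfies
\[
\dist'(\alpha,w)<\kappa t/4\qquad\text{or}\qquad\dist'(\alpha,w)\ge2t .
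\]

Let $z\in U$ satisfy $\dist'(\alpha,z)=t$. Its distance in $\Delta'_U$ to every $w$ is at least $t-\kappa t/4$. By Lemma~\ref{lem:blaschke}, for large $L$,
\[
\dist(\alpha,g(z))\ge t-\kappa t/4-N\log d\ge(1-\kappa/3)\,t .
\]
The right side exceeds $(\eta_j/2)L$, so Lemma~\ref{lem:contract} gives $\dist'(\alpha,g(z))\ge(1+\kappa)(1-\kappa/3)\,t>t$. We have shown that
\begin{equation}\label{eq:out}
z\in U,\quad \dist'(\alpha,z)=t\qquad\Longrightarrow\qquad\dist'(\alpha,g(z))>t .
\end{equation}

Suppose that some path $\sigma$ in $U$ starts at $\alpha$ and meets the circle $\{\dist'(\alpha,\cdot)=t\}$. By \eqref{eq:out}, the path $g\circ\sigma$ has the same two properties, and hence so does $g^k\circ\sigma$ for every $k$. This is impossible, because $g^k\to\alpha$ uniformly on $\sigma$. So $U$ lies inside the circle, and $t\le\eta L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
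Let $V$ be a hole of $Y$, and suppose that $g(V)$ has diameter at most $r$ in $\Delta_{g(V)}$. By (P1) and Lemma~\ref{lem:blaschke}, $V$ is covered by at most $d^N$ balls of radius $r+N\log d$ in $\Delta'_V$. Being connected, $V$ has diameter at most $C(r+1)$ in $\Delta'_V$.

Let $\eta>0$ and let $L$ be large. By Lemma~\ref{lem:small}, each periodic hole $U$ has diameter at most $2\eta L$ in $\Delta_U$. Applying the previous paragraph once, we see that each hole $U$ of $X$ has diameter at most $C(\eta L+1)$ in $\Delta'_U$, hence in $\Delta_U$. Applying it again, we see that each hole $V$ of $Y$ has diameter at most $C(\eta L+1)$ in $\Delta'_V$.

Choose $U$ with $\ell_U(X)=L$, and let $B\subset A_U$ be its barrier. By (P3), each of the at most $C$ components of $B$ has hyperbolic diameter at most $C(\eta L+1)$ in $A_U$. The coordinate $x\colon A_U\to\R/L\Z$ is $1$-Lipschitz, so the projection of $B$ to $\R/L\Z$ has measure at most $C(\eta L+1)$. The vertical segments over the rest of the circle miss $B$, so the rest has measure at most $C$ by Proposition~\ref{prop:barrier} and (W2). Thus
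\[
L\le C_1(\eta L+1),
\]
where $C_1$ does not depend on $\eta$. Take $\eta=1/(2C_1)$. Then either $L$ is below the threshold for this $\eta$, or $L\le2C_1$.
\end{proof}

\section{Bounds on loop degeneration}\label{sec:loop}

By Theorem~\ref{thm:arc}, each hole $V$ of $X_1$ has $\ell_V(X_1)\le dL\le C$. Hence
\begin{equation}\label{eq:collar}
\text{every funnel of $X_1$ has modulus at least $c$.}
\end{equation}

\subsection{Thurston's matrix}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Let $\Gamma$ be the set of primitive closed geodesics of $X$ of length at most $1$, including those around holes. By the collar lemma they are simple and disjoint, so there are at most $2n-3$ of them. Put $M_\gamma=\pi/\ell(\gamma)$, where $\ell$ is hyperbolic length, and define
\[
T_{\gamma\gamma'}=\sum_\delta\frac1{\deg(f\colon\delta\to\gamma')},\qquad\gamma,\gamma'\in\Gamma .
\]
The sum is over the components $\delta$ of $f^{-1}(\gamma')$ that are homotopic to $\gamma$ in $X$. We first show that
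\begin{equation}\label{eq:thurston}
M_\gamma\le(TM)_\gamma+C .
\end{equation}

View the collar of $\gamma$ as a flat cylinder of circumference $1$ and height at least $M_\gamma-1$. Let $V$ be a new hole of $X_1$. The union of $\overline V$ and its funnel is a disk in $X$, so it contains no horizontal circle of the cylinder. Hence every horizontal circle that meets $\overline V$ crosses the funnel. By \eqref{eq:collar}, the heights of these circles have measure at most $C$.

It follows that the horizontal circles contained in $X_1$ fill cylinders of total modulus at least $M_\gamma-C$. Being disjoint, these cylinders fall into at most $C$ homotopy classes in $X_1$. By (W3), a class whose geodesic in $X_1$ is $\delta$ contributes at most $\pi/\ell(\delta)$. This is less than $\pi$ if $\ell(\delta)>1$. Otherwise $\delta$ covers some $\gamma'\in\Gamma$, and $\pi/\ell(\delta)=M_{\gamma'}/\deg(f\colon\delta\to\gamma')$. This proves \eqref{eq:thurston}.

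Next we show that $T^k\to0$. Let $v$ be the positive vector of moduli of the collars. The components of their $f^k$-preimages are disjoint annuli in $X_k$. By induction on $k$, those homotopic to $\gamma$ in $X$ have total modulus at least $(T^kv)_\gamma$. All homotopically non-trivial loops in $X$ have spherical length at least some $s=s(f)>0$. Using (W3) and (H1), we get
\[
(T^kv)_\gamma\le\area(X_k)/s^2\longrightarrow0 .
\]

For given $d$ and $n$ there are only finitely many possible matrices $T$. Since each has spectral radius less than $1$, the entries of $\sum_{k\ge0}T^k$ are at most $C$. Iterating \eqref{eq:thurston} now gives $M_\gamma\le C$.
\end{proof}

\subsection{Compactness}
Call $f$ \emph{normalized} if $0,1,\infty$ lie in three different holes of $X$. Every conjugacy class has a normalized representative.

\begin{prop}\label{prop:compact}
If $f$ is normalized, the holes of $X_1$ have spherical diameters and mutual distances at least $c$. The normalized maps with given $d$ and $n$ lie in a compact subset of $\Rat_d$.
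\end{prop}

\begin{proof}
Take a sequence of normalized maps $f_j$. Pass to a subsequence so that the closed holes of $X_1(f_j)$ converge in the Hausdorff metric. For the first claim, we must show that the limits are pairwise disjoint and that none is a point.

The funnel of a hole separates it from a continuum containing all the other holes, and therefore containing two of the points $0,1,\infty$. So by \eqref{eq:collar}, a limit that is not a point is disjoint from all other limits. Now suppose that some limit is a point $p$. Then a punctured neighborhood of $p$ misses all the limits. Hence $X_1(f_j)$ contains round annuli about $p$ whose moduli tend to infinity, with holes on both sides. So $X_1(f_j)$, and therefore $X(f_j)$, has closed geodesics of length tending to $0$. This contradicts Theorem~\ref{thm:C}(2).

In particular, the fibers of $f_j$ over $0$, $\infty$ and $1$ are at mutual distance at least $c$. Let $P_j,Q_j,R_j$ be homogeneous polynomials of degree $d$ and norm $1$ defining these fibers. Then $f_j=a_jP_j/(b_jQ_j)$ and $a_jP_j-b_jQ_j=e_jR_j$, for some unit vector $(a_j,b_j,e_j)$. Along a subsequence we obtain a limiting relation $aP-bQ=eR$ in which $P,Q,R$ are pairwise coprime. This forces $a,b\ne0$. So $f_j$ converges to the map $aP/(bQ)$, which has degree $d$.
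\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
By (H2), $n$ is constant on $\HH$. Apply Proposition~\ref{prop:compact}, and note that the forgetful map $\Rat_{d,\fm}\to\Rat_d$ is proper.
\end{proof}

\section{Boundaries of hyperbolic components of disjoint type}\label{sec:boundary}

From now on, $\HH$ is a Sierpinski carpet component of disjoint type. The holes of $X$ are then the $n$ periodic Fatou components, and the first return map to each has degree $2$. The M\"obius group acts properly on $\Rat_d$. So any convergent sequence of maps representing points of $\HH$ can be normalized by a bounded sequence of conjugacies.

\subsection{Quadratic-like restrictions}

\begin{prop}\label{prop:ql}
Let $[f_j]\in\HH$ and $f_j\to f$. Along a subsequence, the attracting periodic points of $f_j$ converge to $n$ distinct points. These form $2d-2$ non-repelling cycles of $f$, with unchanged periods, and $f$ has no other non-repelling cycles.

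Each such point $a$, of period $p$, lies in the domain of a quadratic-like restriction $f^p\colon E'_a\to E_a$ with connected Julia set and modulus at least $c$. The disks $E_a$ are pairwise disjoint, and $f^i(E'_a)\subset E_{f^i(a)}$ for $0\le i\le p$.
\end{prop}

\begin{proof}
The first paragraph follows from Proposition~\ref{prop:compact} and (H4).

Consider one of the maps $f_j$ and a hole $U$ of period $p$. Put $\ell=\ell_U(X)\le C$. Let $E$ and $E'$ be the unions of $\overline U$ with its funnels in $X$ and in $X_p$. Then $f_j^p\colon E'\to E$ is proper of degree $2$, and $\ell_U(X_p)=2\ell$. The map $\iota\colon A_U(X_p)\to A_U(X)$ lifts to a map of strips with $\iota(z+2\ell)=\iota(z)+\ell$. The periodic holomorphic function $\iota(z)-z/2$ has the same mean on all horizontal circles, and this mean is real by \eqref{eq:funnel}. So the harmonic function $y-\im\iota$, which is non-negative, has mean $\pi/4$ on the circle $\{y=\pi/2\}$.

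Since $\ell\le C$, Harnack's inequality gives $\im\iota\le\pi/2-c$ on that circle. By the maximum principle the same bound holds on the whole funnel. Thus $f_j^p\colon E'\to E$ is quadratic-like, with modulus at least $c/\ell$ and filled Julia set $\overline U$.

The disks $E$ of different holes are disjoint, and by \eqref{eq:funnel} the disk $f_j^i(E')$ lies in the disk of $f_j^i(U)$. By Proposition~\ref{prop:compact}, we may apply (H6) in a coordinate with $\infty$ in another hole. All the stated properties pass to the limit.
\end{proof}

\subsection{Local rigidity}

\begin{lem}\label{lem:rigid}
Let $f_j$ and $\tilde f_j$ be marked maps representing points of $\HH$. Suppose that both sequences converge to the same marked map $f$, and that their attracting cycles converge. Suppose also that cycles of $f_j$ and $\tilde f_j$ with the same limit have equal multipliers. Then $[f_j]=[\tilde f_j]$ for large $j$.
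\end{lem}

\begin{proof}
\emph{Step 1: stable disks.} Let $b$ be a point of a non-repelling cycle of $f$, of period $p$. Choose smooth Jordan disks
\[
E'_b\Subset W_0\Subset\dots\Subset W_{p-1}\Subset E_b .
\]
If $a$ is in the cycle and $f^i(a)=b$ with $0\le i<p$, let $D_a$ be the component of $f^{-i}(W_i)$ containing $a$. Do this for every cycle. By Proposition~\ref{prop:ql}, the $D_a$ are smooth Jordan disks with disjoint closures. The component $D'_a$ of $f^{-1}(D_{f(a)})$ containing $a$ is compactly contained in $D_a$. Exactly one map $D'_a\to D_{f(a)}$ in each cycle has degree $2$, and this accounts for all $2d-2$ critical points.

Write $F=f_j$ and $G=\tilde f_j$, with $j$ large. The same picture holds for $F$ and $G$, with the same disks $D_a$ and with nearby disks $D'_a(F)$ and $D'_a(G)$. The first return map of $F$ to $D_a$ is quadratic-like and has an attracting fixed point. So its filled Julia set is the closure of a Fatou component $U_a(F)$, which is a quasidisk. On $U_a(F)$ the return map is conformally conjugate to $z(z+\lambda)/(1+\bar\lambda z)$, where $\lambda$ is the multiplier. The same holds for $G$. Hence there is a conformal conjugacy $\chi$ from $F$ to $G$, defined on $\Omega=\bigcup U_a(F)$, with $\chi(U_a(F))=U_a(G)$.

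\emph{Step 2: extending $\chi$.} Let $S=\wC\setminus\bigcup D_a$. Let $\theta\colon F^{-1}(S)\to G^{-1}(S)$ be the branch of $G^{-1}\circ F$ close to the identity. Define $\phi_0$ to be the identity on $S$. On $\overline{D_a}\setminus D'_a(F)$, let it be a diffeomorphism onto $\overline{D_a}\setminus D'_a(G)$ that is close to the identity, equals the identity on the outer boundary, and equals $\theta$ on the inner boundary. Extend it to all the annuli $D'_a(F)\setminus\overline{U_a(F)}$ by successive lifts, using $G\circ\phi_0=\phi_0\circ F$.

The result is quasiconformal, so it extends to an orientation-preserving conjugacy on the curves $\partial U_a(F)$. The only orientation-preserving homeomorphism of the circle that commutes with $z^2$ is the identity. So these boundary values agree with those of $\chi$. Setting $\phi_0=\chi$ on $\Omega$, we get a quasiconformal homeomorphism of $\wC$, because quasicircles are removable.

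\emph{Step 3: pullback.} Define a homeomorphism $\phi_1$ with $G\circ\phi_1=\phi_0\circ F$ as follows. It equals $\theta$ on $F^{-1}(S)$ and $\phi_0$ on the disks $D'_a(F)$. On each remaining component of $F^{-1}(\bigcup D_a)$, where $F$ is univalent, it is the lift that agrees with $\theta$ on the boundary.

Outside $\bigcup D'_a(F)$, the map $\phi_0$ is uniformly close to the identity. So is $\phi_1$, after an isotopy supported in the remaining components (Alexander's trick). Hence $\phi_1$ is isotopic to $\phi_0$ relative to $\bigcup D'_a(F)$, and in particular relative to $\Omega$.

The set $\Omega$ is forward invariant and contains the critical values of $F$. Lifting the isotopy repeatedly, we get homeomorphisms $\phi_k$ with $G\circ\phi_{k+1}=\phi_k\circ F$ and $\phi_k=\chi$ on $\Omega$. They are uniformly quasiconformal, and $\phi_k$ is conformal on $F^{-k}(\Omega)$. By (H1), these sets increase to a set of full measure. So a subsequence converges to a M\"obius map $M_j$. It extends $\chi$, and therefore conjugates $F$ to $G$.

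\emph{Step 4: the marking.} The map $M_j$ sends the $n\ge3$ attracting periodic points of $f_j$ to those of $\tilde f_j$ with the same limits. So $M_j\to\mathrm{id}$. Let $z$ be the $k$-th marked fixed point of $f$. Then $M_j$ sends the $k$-th fixed point of $f_j$ to a fixed point of $\tilde f_j$ near $z$. If $z$ is a simple fixed point, that must be the $k$-th one. Otherwise $z$ is non-repelling, and $D'_z(\tilde f_j)$ contains exactly two fixed points of $\tilde f_j$, one attracting and one repelling. Whether the $k$-th fixed point is attracting is constant on $\HH$, so again $M_j$ respects the marking.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
Let $\Psi=\brho^{-1}\colon\D^{2d-2}\to\HH$, and let $p_i$ be the period of the $i$-th cycle. Fix $\lambda\in\overline\D{}^{2d-2}$. The cluster set of $\Psi$ at $\lambda$ is non-empty and connected, since $\overline\HH$ is compact and the polydisk is convex. By Proposition~\ref{prop:ql}, each map in it has $2d-2$ distinct cycles with periods $p_i$ and multipliers $\lambda_i$.

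The rational maps with such cycles marked form a quasi-projective variety. By (H4), all their other cycles are repelling. Flexible Latt\`es maps have only repelling cycles, so by (H5) each irreducible component of the variety represents a single conjugacy class. The cluster set is therefore finite, and hence a single point. Thus $\Psi$ extends to a continuous map $\overline\D{}^{2d-2}\to\overline\HH$, which is onto by compactness.

Suppose that $\Psi(\lambda)=\Psi(\tilde\lambda)=[f]$. Take $t_j\nearrow1$. After passing to a subsequence, choose marked representatives $f_j$ of $\Psi(t_j\lambda)$ and $\tilde f_j$ of $\Psi(t_j\tilde\lambda)$ that both converge to $f$, with convergent attracting cycles. If a cycle of $f_j$ and a cycle of $\tilde f_j$ converge to the same cycle of $f$, of multiplier $\mu$, then both have multiplier $t_j\mu$. By Lemma~\ref{lem:rigid}, $\Psi(t_j\lambda)=\Psi(t_j\tilde\lambda)$ for large $j$. So $\lambda=\tilde\lambda$ by (H3).

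Thus $\Psi$ is a continuous bijection between compact Hausdorff spaces, hence a homeomorphism. It maps the topological boundary of the polydisk, which is a sphere, onto $\partial\HH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first statement is part of Proposition~\ref{prop:ql}. A hybrid conjugacy preserves the multiplier $\lambda$ of a non-repelling fixed point. For $|\lambda|<1$ this holds because the conjugacy is conformal near the point, and for $|\lambda|=1$ the multiplier is invariant under all orientation-preserving conjugacies \cite{Nai82}. So the restriction straightens to $z^2+\lambda/2-\lambda^2/4$. The map $\lambda\mapsto\lambda/2-\lambda^2/4$ is a homeomorphism from $\overline\D$ onto the closed main component of the Mandelbrot set. The second statement now follows from Theorem~\ref{thm:A}(2).
\end{proof}

\appendix

\section{Degenerations of Riemann surfaces}

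\subsection{Extremal width and collars}
The \emph{extremal width} $\Width(\mathcal F)$ of a family of curves is the infimum of the areas of the conformal metrics in which all its curves have length at least $1$; see \cite{Ahl73}. We use three standard properties.

\begin{enumerate}
\item[(W1)] Let $\phi$ be a non-constant holomorphic map. If every curve of $\mathcal F$ contains the $\phi$-image of a curve of $\mathcal G$, then $\Width(\mathcal F)\le\Width(\mathcal G)$. (Push the area form of a metric forward by $\phi$.)
\item[(W2)] A family of vertical segments of length at most $h$, one over each point of a measurable set $E$, has width at least $|E|/h$.
\item[(W3)] In an annulus of modulus $\mu$, the crossing curves have width $1/\mu$ and the homotopically non-trivial loops have width $\mu$. Disjoint annuli homotopic to a closed geodesic of length $\ell$ have total modulus at most $\pi/\ell$.
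\end{enumerate}

We use the \emph{collar lemma} in the following form \cite[\S3.8]{Hub06}. On a complete hyperbolic surface, the primitive closed geodesics of length at most $1$ are simple and have pairwise disjoint collars. The collar of a geodesic of length $\ell$ has modulus at least $\pi/\ell-1$.

\subsection{The thin-thick decomposition}
The next lemma is a form of the thin-thick decomposition in \cite{Kah06}. The top intervals are those that appear in Basmajian's identity \cite{Bas93}.

\begin{lem}\label{lem:thin}
Let $S$ have $m\ge3$ holes, as in \S\ref{sec:core}. Then $S$ has at most $6m$ oriented short classes of arcs. For each hole $V$, the short intervals cover the top of $A_V(S)$ except for a set of length at most $8\pi m$.
\end{lem}

\begin{proof}
Let $Q$ be the complement of the funnels in $S$. It has geodesic boundary and area $2\pi(m-2)$, and its double is a closed surface of genus $m-1$. Short classes double to primitive closed geodesics of length at most $1$. By the collar lemma, there are at most $3m-6$ of these. This proves the first claim.

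For a point $p$ on the geodesic around $V$, let $\tau(p)$ be the time up to which the inward perpendicular at $p$ realizes the distance to $\partial Q$. These initial segments are disjoint and sweep out area at least $\int\tau(p)\,dp$. So the set where $\tau\ge1/4$ has length at most $8\pi m$.

If $\tau(p)<1/4$, then in the universal cover another boundary geodesic passes within $1/2$ of $p$. Since $\sinh(1/2)<1$, it subtends an angle greater than $\pi/2$ at $p$. It is disjoint from the boundary geodesic through $p$, so it must cross the perpendicular. This perpendicular is the vertical line of $A_V(S)$ through $p$, which therefore ends in a short interval.
\end{proof}

\subsection{Proper maps between disks}

\begin{lem}\label{lem:blaschke}
Let $h\colon\Delta'\to\Delta$ be a proper holomorphic map of degree $k$ between hyperbolic disks. For all $z\in\Delta'$ and $w\in\Delta$,
\[
\dist_\Delta(h(z),w)\ge\dist_{\Delta'}(z,h^{-1}(w))-\log k .
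\]
\end{lem}

\begin{proof}
Green's function of the disk at hyperbolic distance $r$ from the pole is the decreasing function
\[
u(r)=-\log\tanh(r/2)=2\sum_{i\ge0}\frac{e^{-(2i+1)r}}{2i+1}.
\]
Let $w_1,\dots,w_k$ be the preimages of $w$, with multiplicity, and let $r=\min_j\dist_{\Delta'}(z,w_j)$. We may assume that $r>\log k$. Since $h$ is a Blaschke product,
\[
u\big(\dist_\Delta(h(z),w)\big)=\sum_ju\big(\dist_{\Delta'}(z,w_j)\big)\le k\,u(r)\le u(r-\log k).
\]
The last inequality holds term by term in the series.
\end{proof}

\end{document}
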